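\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Global regularity for fractional Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55, 35R11, 35B40}
\keywords{fractional Schr\"odinger maps, critical regularity, scattering}

\begin{abstract}
We prove global regularity and scattering for $\partial_tu=u\times(-\triangle)^su$ with target $S^2$ and data which are small in the critical Sobolev space, for every dimension $n\geq2$ and every $s>0$, $s\neq\frac12$. In the energy subcritical range $s>\frac n2$ we obtain global regularity for data of any size.
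\end{abstract}

\maketitle

\section{The problem}

Fix $s>0$ and a point $p$ of the unit sphere $S^2\subset\R^3$. A map $u:\R^{1+n}\to S^2$ which tends to $p$ at spatial infinity is a \emph{fractional Schr\"odinger map} with data $\varphi$ if
\begin{equation}\label{eq:main}
\partial_tu=u\times(-\triangle)^su,\qquad u(0)=\varphi.
\end{equation}
We write $H^\sigma_p$ for the set of maps $\varphi:\R^n\to S^2$ with $\varphi-p\in H^\sigma$. Data are called \emph{smooth} if they lie in $H_p^\infty=\bigcap_\sigma H^\sigma_p$, and solutions are called smooth if they are continuous in time with values in $H^\infty_p$. Smooth solutions conserve
\begin{equation}\label{eq:cons}
\int_{\R^n}|u-p|^2\,dx\qquad\text{and}\qquad\int_{\R^n}\big|(-\triangle)^{\frac s2}u\big|^2\,dx.
\end{equation}
The scaling $u\mapsto u(\lambda^{2s}t,\lambda x)$ leaves the $\dot H^{n/2}$ norm invariant, so the problem is energy critical when $s=\frac n2$ and subcritical when $s>\frac n2$.

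Two values of $s$ have received most of the attention. For $s=1$ we have the Schr\"odinger maps problem, where Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} proved global well-posedness for small data in $\dot H^{n/2}$, $n\geq2$. For $s=\frac12$ we have the half-wave maps problem. There Krieger and Sire \cite{KS} proved global regularity for small critical Besov data when $n\geq5$; see \cite{KK,Liu,Mar,RS} for extensions.

Much less is known for other $s$. After work on a model equation in \cite{DRS}, Dughayshim and Schikorra \cite{DS} recently proved global existence for $\frac12<s<1$ and $n\geq5$, for regular data which are small in the Besov space $\dot B^{n/2}_{2,1}$. To our knowledge this is the only critical result with $s\neq\frac12,1$. It leaves open the dimensions $n=2,3,4$, smallness in the larger space $\dot H^{n/2}$, and the ranges $s<\frac12$ and $s>1$. Our aim is to settle all of these cases.

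\begin{thm}\label{thm:small}
Let $n\geq2$, $s>0$, $s\neq\frac12$. There is $\epsilon_0=\epsilon_0(n,s)>0$ such that \eqref{eq:main} has a unique global smooth solution for every smooth $\varphi$ with
\begin{equation}\label{eq:smalldata}
\|\varphi\|_{\dot H^{n/2}}<\epsilon_0.
\end{equation}
Moreover, the following hold.
\begin{itemize}
\item[(i)] We have $\sup_t\|u(t)\|_{\dot H^\sigma}\lesssim\|\varphi\|_{\dot H^\sigma}$ for $\sigma=\frac n2$, and also for any given $\sigma>\frac n2$ if the constants are allowed to depend on $\sigma$.
\item[(ii)] Two such solutions satisfy $\sup_t\|u(t)-u'(t)\|_{L^2}\lesssim\|\varphi-\varphi'\|_{L^2}$. The solution map extends to a continuous map from the set of all $\varphi\in H_p^{n/2}$ obeying \eqref{eq:smalldata} into $C_b(\R;H_p^{n/2})$.
\item[(iii)] All these solutions scatter: there are $\varphi_\pm\in H^{n/2}(\R^n;T_pS^2)$ with
\[
\lim_{t\to\pm\infty}\big\|u(t)-p-e^{t\,p\times(-\triangle)^s}\varphi_\pm\big\|_{\dot H^{n/2}}=0.
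\]
\end{itemize}
\end{thm}

Our estimates need smallness only at high frequencies, and so they also apply to large data.

\begin{thm}\label{thm:large}
Let $n\geq2$, $s>0$, $s\neq\frac12$.
\begin{itemize}
\item[(i)] If a smooth solution has a finite maximal time of existence $T^*$, then, with $P_{>k}$ the smooth projection to frequencies above $2^k$,
\[
\inf_k\sup_{0\leq t<T^*}\|P_{>k}u(t)\|_{\dot H^{n/2}}>0.
\]
\item[(ii)] If $s>\frac n2$, then \eqref{eq:main} has a global smooth solution for all smooth data.
\item[(iii)] If $s<1$, then every $\varphi_*\in H_p^{n/2}$ has a neighbourhood in which the smooth data have solutions on a common interval $[-T,T]$. The solution map extends continuously from this neighbourhood into $C([-T,T];H_p^{n/2})$, and it is Lipschitz for the $L^2$ distance.
\end{itemize}
\end{thm}

The starting point is an idea of \cite{KS}: localise the identity $u\cdot u=1$ in frequency, and use it to trade the dangerous nonlocal interactions for commutators and high-high interactions. In \cite{KS} this controls the error terms in a wave equation. We apply it directly to the first order equation. The tangential part of a cross product always contains the normal part of one of the factors, and the localised identity shows that normal parts are quadratic. Thus the tangential part of the nonlinearity is cubic, whatever the order of the operator.

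Several other ingredients have a history. Our frames are built by parallel transport in the frequency parameter, a version of Tao's renormalisation \cite{Tao}; see also \cite{ST}. The bilinear estimates come from the interaction functional of Planchon and Vega \cite{PV}, which was applied to Schr\"odinger maps in \cite{Smi,Dod}. We use it in the translation invariant, density-flux form of Ifrim and Tataru \cite{IT}. Zhang and Zhou \cite{ZZ} combine related bilinear estimates with $U^p,V^p$ spaces for the Ishimori system, and Bejenaru \cite{Bej} has constructed, in a different way, a resolution space for $s=1$ which retains the bilinear estimate. The passage to rough data follows the strategy of \cite{Tat,BIKT}.

\begin{rem}
For $s=1$ the small data theory is due to \cite{BIKT}, and for $s=1$, $n=2$ there are continuation criteria in terms of space-time norms below the ground state energy \cite{DoSm,CH}. We need $s\neq\frac12$ so that separated frequencies travel at different speeds, and $n\geq2$ for the $L^4_{t,x}$ Strichartz estimate. We make no claim for $s=\frac12$ or $n=1$. Rough solutions are asserted to be unique only as limits of smooth ones.
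\end{rem}

\section{Passage to a magnetic Schr\"odinger equation}

Throughout, implied constants may depend on $n$ and $s$, and
\[
L=(-\triangle)^s,\quad\alpha=2s,\quad\beta=\min\{\alpha,1\},\quad\gamma=\frac{n+\beta}2,\quad\mu=\frac{n+\alpha-\beta}2.
\]
Note that $\frac n2<\gamma<n$. Let $\chi$ be a smooth radial cutoff to $|\xi|\leq2$ which equals $1$ for $|\xi|\leq1$. For $h\in\R$ and $k\in\Z$ put
\[
P_{\leq h}=\chi(2^{-h}D),\qquad P_k=P_{\leq k}-P_{\leq k-1},\qquad\tilde P_k=\sum_{|l-k|\leq2}P_l.
\]
We abbreviate their action on $f$ by $f_{\leq h}$, $f_k$, $\tilde f_k$. Constants are preserved by $P_{\leq h}$ and annihilated by $L$. With $\cH_k=\{(l,l'):l,l'\geq k-4,\ |l-l'|\leq10\}$ we have
\begin{equation}\label{eq:tri}
P_k(fg)=P_k(f_{\leq k-5}\tilde g_k)+P_k(\tilde f_kg_{\leq k-5})+\sum_{\cH_k}P_k(f_lg_{l'}).
\end{equation}

Let $\tau_yf=f(\cdot-y)$ denote spatial translation. We write $F\preceq|f||g|$ if
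\[
|F|\lesssim\int|\tau_yf||\tau_zg|\,d\pi(y,z)
\]
for a probability measure $\pi$ independent of $(t,x)$. The same notation is used for one factor, and for sums, where each term has its own measure.

\subsection*{The constraint}
Let $u$ be a smooth solution. We work with real solutions $v$ of the linearised problem
\begin{equation}\label{eq:lin}
\partial_tv=\cT(u,v):=u\times Lv+v\times Lu,\qquad u\cdot v=0.
\end{equation}
The derivatives $v=\partial_ju$ are examples. Applying \eqref{eq:tri} to $u\cdot u=1$, as in \cite{KS}, and to $u\cdot v=0$ gives
\begin{align}
u_{\leq k-5}\cdot u_k&=-[P_k,u_{\leq k-5}\cdot]\tilde u_k-\frac12\sum_{\cH_k}P_k(u_l\cdot u_{l'}),\label{eq:orthu}\\
u_{\leq k-5}\cdot v_k&=-[P_k,u_{\leq k-5}\cdot]\tilde v_k-\sum_{\cH_k}P_k(u_l\cdot v_{l'})-P_k(\tilde u_k\cdot v_{\leq k-5}).\label{eq:orthv}
\end{align}
There is a low frequency counterpart. For $f\in\{u,v\}$ and $-6\leq h\leq-5$,
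\begin{equation}\label{eq:orthlow}
u_{\leq h}\cdot f_{\leq h}-u\cdot f\preceq\sum_{i,j\leq0}2^{i+j}|u_i||f_j|+\sum_{\cH_0}|u_l||f_{l'}|.
\end{equation}
Indeed, $u\cdot f=P_{\leq h}(u\cdot f)$, so the left side is a bilinear multiplier whose smooth symbol vanishes when either input frequency is zero. This accounts for the terms with $i,j\leq0$. Of the other pairs, only those in $\cH_0$ contribute.

For a sequence $c$ and $m\in\Z\cup\{-\infty\}$ define
\[
|c|_m^2=\sum_j\min\{1,2^{\frac\beta8(j-m)}\}c_j^2,\qquad\bar c_k=\sum_j2^{-\frac\beta2|j-k|}c_j.
\]
Thus $|c|_{-\infty}$ is the $\ell^2$ norm. Convolution with $2^{-\beta|\cdot|/4}$ is bounded for $|\cdot|_m$, uniformly in $m$. Put $c_j(\varphi)=2^{nj/2}\|\varphi_j\|_{L^2}$. By \eqref{eq:orthlow}, Bernstein's inequality and scaling, every $\varphi\in H_p^{n/2}$ satisfies
\begin{equation}\label{eq:length}
\big\|1-|\varphi_{\leq h}|^2\big\|_{L^\infty}\lesssim|c(\varphi)|_m^2\qquad(h\geq m).
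\end{equation}

\subsection*{Frames}
A \emph{frame} over a map $U$ into $S^2$ is a pair $e=(e^1,e^2)$ of $\C^3$-valued fields with bounded first derivatives such that
\[
e^a\times U=ie^a,\qquad|e^1|^2+|e^2|^2=2.
\]
We use two fields because a single nowhere vanishing one need not exist for large data. Dot products are complex bilinear, and $e\cdot X=(e^1\cdot X,e^2\cdot X)\in\C^2$. For $X,X'\in\R^3$,
\begin{equation}\label{eq:cross}
|X|^2=|e\cdot X|^2+(U\cdot X)^2,\qquad|e\cdot(X\times X')|\leq|U\cdot X||X'|+|X||U\cdot X'|.
\end{equation}
\emph{Connection matrices} for $e$ are anti-Hermitian $2\times2$ matrices $\Omega_\nu$, $\nu\in\{t,1,\dots,n\}$, such that the tangential part of $\partial_\nu e$ is $\Omega_\nu e$. We write $\Omega=(\Omega_1,\dots,\Omega_n)$ for the spatial ones.

Suppose that $|u_{\leq h}|\geq\frac12$ for $h\geq m$, and let $U(h)=u_{\leq h}/|u_{\leq h}|$. Given a frame over $U(m)$ with connection matrices $\Omega_\nu$, we obtain frames over $U(h)$ by solving $\partial_he=-(e\cdot\partial_hU)U$. The curvature of the sphere is $R(X,X')e=e\times(X\times X')$, and therefore
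\begin{equation}\label{eq:frame}
\partial_\nu e=-(e\cdot\partial_\nu U)U+(\Omega_\nu+iA_\nu)e,\qquad A_\nu(h)=\int_m^hU\cdot(\partial_{h'}U\times\partial_\nu U)\,dh'.
\end{equation}
Fix $e_p\in\C^3$ with $e_p\times p=ie_p$ and $|e_p|^2=2$. We allow $m=-\infty$, in which case we start from $(e_p,0)$ and put $\Omega_\nu=0$. This is legitimate since, by Bernstein's inequality, $\partial_hU$ and its first derivatives in $(t,x)$ are $O_u(2^{nh/2})$ as $h\to-\infty$.

\subsection*{The equation at unit frequency}
Assume $m<-5$. Put $q=u_{\leq-5}$ and $w=v_{\leq-5}$, and take $U$, $e$, $A_\nu$ at $h=-5$. By \eqref{eq:tri}, $\partial_tv_0=q\times Lv_0+F_1+F_2+F_3$, where
\begin{gather*}
F_1=[P_0,q\times]L\tilde v_0+P_0(\tilde v_0\times Lq),\\
F_2=P_0\cT(\tilde u_0,w),\qquad F_3=\sum_{\cH_0}P_0\cT(u_l,v_{l'}).
\end{gather*}
Let $\ell\in C_c^\infty(\R^n)$ be real and equal to $|\xi|^\alpha$ for $2^{-4}\leq|\xi|\leq2^4$. Let $\check\ell$ be the kernel of $\ell(D)$ and put $\ell_j=\partial_j\ell$, so that $y^j\check\ell(y)$ is the kernel of $i\ell_j(D)$. We have $e\cdot(q\times Lv_0)=i|q|\,e\cdot\ell(D)v_0$. Commuting $e$ with $\ell(D)$, we find that
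\[
\psi=\tilde P_0(e\cdot v_0)
\]
solves, with summation over $j=1,\dots,n$,
\begin{equation}\label{eq:psi}
\big(\partial_t-iL+\Omega_j\ell_j(D)\big)\psi=\tilde P_0\big[e\cdot(F_1+F_2+F_3)+F_4+F_5\big]+F_6.
\end{equation}
Here
\begin{align*}
F_4&=i(|q|-1)\,e\cdot Lv_0+\partial_te\cdot v_0,\\
F_5&=i\int_{\R^n}\int_0^1y^j\check\ell(y)\big[\tau_{\theta y}(\partial_je)\cdot\tau_yv_0-\Omega_j\tau_y(e\cdot v_0)\big]\,d\theta\,dy,\\
F_6&=[\Omega_j,\tilde P_0]\ell_j(D)(e\cdot v_0).
\end{align*}

\section{Technical preliminaries}

We shall use norms which depend only on the modulus of a function, so that multiplication by the frame costs nothing. Functions may be vector valued, and a product inside a norm then means the product of the moduli.

For a locally Lipschitz $\phi:\R\to L^2(\R^n)$ with Fourier support in $2^{k-3}\leq|\xi|\leq2^{k+3}$, set
\[
[\phi]_k=2^{\frac n2k}\|\phi\|_{L_t^\infty L_x^2}+2^{\frac{n+\alpha}4k}\|\phi\|_{L^4_{t,x}}+2^{\frac n2k}\sup_y\big\|\tau_y\phi\,(\partial_t-iL)\phi\big\|_{L^1_{t,x}}^{1/2}.
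\]
Call $\phi$ a \emph{$k$-wave} if $[\phi]_k\leq1$. Let $\lambda(j)=\min\{2^{\beta j/2},2^{(n+\alpha)j/2}\}$. A \emph{$k$-atom} is a function $\lambda(l-k)\phi$, where $l\in\Z$ and $\phi$ is an $l$-wave. Define
\begin{align*}
\|g\|_{B_k}&=\sup_{k\text{-atoms }\phi}\|g\phi\|_{L^2_{t,x}},&\|f\|_{S_k}&=\sup_{\|g\|_{B_k}\leq1}\|fg\|_{L^2_{t,x}},\\
\|F\|_N&=\sup_{0\text{-waves }\phi}\|F\phi\|_{L^1_{t,x}},&\|V\|_{\cP}&=\sup_{0\text{-atoms }\phi}\iint|V||\phi|^2.
\end{align*}
Write $B=B_0$. Functions given on a time interval are extended by zero when these norms are taken.

All four norms are translation invariant and monotone in the modulus, and they obey Minkowski's integral inequality. Hence the translations implicit in $\preceq$ do not affect any estimate below. A dyadic rescaling of the equation merely shifts the index of $S_k$. The definitions give $\|\phi\|_{S_k}\leq[\phi]_k$ and
\begin{equation}\label{eq:rules}
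\|gF\|_N\leq\|g\|_B\|F\|_{L^2_{t,x}},\quad\|Vf\|_N\leq\|V\|_\cP\|f\|_{S_0},\quad\|gg'\|_\cP\leq\|g\|_B\|g'\|_B.
\end{equation}
From $\lambda(i+j)\geq\lambda(i)\lambda(j)$ and from Fubini's theorem, respectively, we get
\begin{equation}\label{eq:convex}
\|f\|_{S_k}\leq\lambda(l-k)^{-1}\|f\|_{S_l},\qquad\big\|(|g|*|f|^2)^{\frac12}\big\|_{S_k}\leq\|g\|_{L^1(\R^n)}^{\frac12}\|f\|_{S_k}.
\end{equation}
The magnetic potential will be measured in the norm
\[
\|V\|_Y=\sup_{\omega\in S^{n-1}}\int_\R\ \sup_{t,\ x\cdot\omega=r}|V(t,x)|\,dr.
\]
If $\|V\|_Y<\infty$, then integration along lines gives $\|V\|_{L^\infty}\leq\|\nabla_xV\|_Y$.

\begin{lem}\label{lem:linear}
There is $\eta>0$ with the following property. Let $I$ be a compact interval and $t_0\in I$. Let $\psi:I\to L^2$ be Lipschitz, with Fourier support in $\frac18\leq|\xi|\leq8$, and suppose that
\[
(\partial_t-iL+\Omega_j\ell_j(D))\psi=F,
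\]
where the $\Omega_j$ are anti-Hermitian, $\|\Omega\|_Y\leq K$ and $\|\nabla_x\Omega\|_Y\leq\eta$. Then
\begin{gather}
Z(\psi)^2:=\sup_{\|V\|_Y\leq1}\iint_{I\times\R^n}|V||\psi|^2\lesssim\|\psi(t_0)\|_{L^2}^2+\sup_y\|\tau_y\psi\,F\|_{L^1_{t,x}},\label{eq:smoothing}\\
\|\psi\|_{S_0}\lesssim(1+K)^2\big(\|\psi(t_0)\|_{L^2}+\|F\|_N\big).\label{eq:energy}
\end{gather}
\end{lem}

\begin{proof}
\emph{Proof of \eqref{eq:smoothing}.} By a smooth partition of unity, split $\psi$ into $O_\kappa(1)$ pieces $\phi=\zeta(D)\psi$. Each has Fourier support in a ball of small radius $\kappa$ about a point $\xi_*$ of the annulus. We claim that
\begin{equation}\label{eq:flux}
\partial_t|\phi|^2=\operatorname{div}\big(\nabla\ell(\xi_*)|\phi|^2+R\big)+G,\qquad R\preceq(\kappa+\eta)|\phi||\phi|,
\end{equation}
with implied constant independent of $\kappa$ and $\eta$, and
\[
\|G\|_{L^1_{t,x}}\leq C_\kappa\big(\sup_y\|\tau_y\psi\,F\|_{L^1_{t,x}}+\eta Z(\psi)^2\big).
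\]
The Hermitian form $2\operatorname{Re}\langle iL\phi,\phi\rangle$ has symbol $i(\ell(\xi)-\ell(\xi'))$. It is thus the divergence of the form with symbol $\int_0^1\nabla\ell(\xi'+\theta(\xi-\xi'))\,d\theta$. This differs from $\nabla\ell(\xi_*)$ by a symbol which is $O(\kappa)$, together with its derivatives at scale $\kappa$. After a cutoff at that scale, the difference has a kernel of mass $O(\kappa)$.

Since $\Omega_j$ is anti-Hermitian,
\[
2\operatorname{Re}\langle\Omega_j\ell_j(D)\phi,\phi\rangle=\sum_{a,b}\Omega_j^{ab}\big(\bar\phi_a\,\ell_j(D)\phi_b-\phi_b\,\overline{\ell_j(D)\phi_a}\big).
\]
As before, the bracket is the divergence of an expression $\preceq|\phi||\phi|$. Moving $\Omega_j^{ab}$ inside the divergence produces one contribution to $R$, as $\|\Omega\|_{L^\infty}\leq\eta$, and one to $G$. Finally, the source term in the equation for $\phi$ is $\zeta(D)F+[\Omega_j,\zeta(D)]\ell_j(D)\psi$, and the commutator is $\preceq C_\kappa|\nabla_x\Omega||\psi|$. This proves the claim.

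Integrating \eqref{eq:flux} over $\R^n$ bounds $\|\phi\|^2_{L^\infty_tL^2_x}$ by $\|\phi(t_0)\|_{L^2}^2+\|G\|_{L^1}$. Next let $\omega$ be the direction of $\nabla\ell(\xi_*)$, and put $\rho(t,r)=\int_{x\cdot\omega=r}|\phi|^2$. Integration over $I\times\{x\cdot\omega<r\}$ gives
\[
\big(|\nabla\ell(\xi_*)|-C(\kappa+\eta)\big)\sup_r\int_I\rho(t,r)\,dt\lesssim\|\phi(t_0)\|_{L^2}^2+\|G\|_{L^1}.
\]
The supremum is finite by Bernstein's inequality, and it dominates $Z(\phi)^2$. Since $|\nabla\ell(\xi_*)|\sim1$, we may fix $\kappa$ small, sum over the pieces, and take $\eta$ small enough to absorb $\eta Z(\psi)^2$.

\emph{Proof of \eqref{eq:energy}.} The Hessian of $|\xi|^\alpha$ is nondegenerate because $\alpha\neq1$. At unit frequency the kernel of $e^{itL}$ is therefore $O(\langle t\rangle^{-n/2})=O(|t|^{-1})$, and the Strichartz estimate $\|e^{itL}g\|_{L^4_{t,x}}\lesssim\|g\|_{L^2}$ holds \cite{KT}. Continue $\psi$ outside $I$ by free waves, and put
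\[
\Lambda^2=\sup_{t_1<t_2<\dots}\sum_i\|g_i\|_{L^2}^2,\qquad g_i=e^{-it_{i+1}L}\psi(t_{i+1})-e^{-it_iL}\psi(t_i),
\]
the supremum being over finite partitions. The embedding $V^2\subset U^4$ \cite[Corollary 2.6]{HHK} says that $e^{-itL}\psi$ is a sum of step functions, such that the $\ell^4L^2$ norms of their values add up to $O(\|\psi(t_0)\|_{L^2}+\Lambda)$. The first two terms of $[\psi]_0$ are thus $O(\|\psi(t_0)\|_{L^2}+\Lambda)$.

Suppose first that $\Omega=0$, so that $g_i=\int_{t_i}^{t_{i+1}}e^{-itL}F\,dt$. Take $\zeta_i\in C_c^\infty(t_i,t_{i+1})$ with $0\leq\zeta_i\leq1$ and $\int|\zeta_i'|\leq2$. Then $\phi=\sum\zeta_i(t)e^{itL}g_i$ satisfies $[\phi]_0^2\lesssim\sum\|g_i\|_{L^2}^2$. Pairing $\phi$ with $F$ and letting $\zeta_i\to1$ on $(t_i,t_{i+1})$, we obtain
\begin{equation}\label{eq:variation}
\Lambda\lesssim\|F\|_N.
\end{equation}
The third term of $[\psi]_0$ is at most $([\psi]_0\|F\|_N)^{1/2}$. As $[\psi]_0$ is finite, it follows that $[\psi]_0\lesssim\|\psi(t_0)\|_{L^2}+\|F\|_N$.

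In general, \eqref{eq:smoothing} gives $Z(\phi)\lesssim1$ for every $0$-wave $\phi$. By Cauchy--Schwarz and \eqref{eq:smoothing} again,
\[
\|\Omega_j\ell_j(D)\psi\|_N\lesssim KZ(\psi)\lesssim K\|\psi(t_0)\|_{L^2}+K([\psi]_0\|F\|_N)^{\frac12}.
\]
We insert this into the estimate for $\Omega=0$ and absorb $[\psi]_0$.
\end{proof}

Since $\|F\|_N\leq\|F\|_{L^1_tL^2_x}$, rescaling \eqref{eq:energy} gives in particular
\begin{equation}\label{eq:trivial}
\|f_k\|_{S_k}\lesssim2^{\frac n2k}\big(\|f_k(t_0)\|_{L^2}+\|(\partial_t-iL)f_k\|_{L^1_tL^2_x}\big).
\end{equation}

\begin{lem}\label{lem:bilinear}
For all $j,k\in\Z$ we have
\begin{gather}
\|fg\|_{L^2_{t,x}}\lesssim2^{-\frac\beta2j-\mu k}\|f\|_{S_j}\|g\|_{S_k},\qquad\|f\|_B\lesssim\min\{2^{-\frac\beta2j},2^{-\mu j}\}\|f\|_{S_j},\label{eq:bilinear}\\
\|f\|_{L^\infty_tL^2_x}\leq2^{-\frac n2k}\|f\|_{S_k},\qquad\|V\|_\cP\lesssim\min\{\|V\|_{L^1_tL^\infty_x},\|V\|_Y\}.\label{eq:embed}
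\end{gather}
\end{lem}

\begin{proof}
We first prove the product estimate for a $j$-wave $\phi$ and a $k$-wave $\phi'$. Since $\mu\geq\frac\beta2$, we may assume $j\leq k$. If $k-j=O(1)$, we place both factors into $L^4_{t,x}$.

Let $k-j$ be large and put $\Theta=\max\{2^{(\alpha-1)j},2^{(\alpha-1)k}\}$. Split each wave into pieces as in the preceding proof, and call a pair of pieces $\phi,\phi'$ again. They obey the rescaled identity \eqref{eq:flux} with $\eta=0$. The two velocities have sizes $\sim2^{(\alpha-1)j}$ and $\sim2^{(\alpha-1)k}$. Since $\alpha\neq1$, their difference has size $\sim\Theta$. Let $\omega$ be its direction, and let $\rho,\rho'$ be the integrals of $|\phi|^2,|\phi'|^2$ over the hyperplanes $x\cdot\omega=r$. On a compact interval $I$ consider
\[
\mathcal I_a(t)=\iint_{r<r'}\rho(t,r)\rho'(t,r'+a)\,dr\,dr',\qquad Q_a=\int_I\int_\R\rho(t,r)\rho'(t,r+a)\,dr\,dt.
\]
We have $\mathcal I_a\leq C_\kappa2^{-n(j+k)}$, and the source terms $G$ contribute no more than this to $\int_I\partial_t\mathcal I_a\,dt$. The main fluxes contribute $\sim\Theta Q_a$, and the remainders $R$ contribute $O(\kappa\Theta\sup_{a'}Q_{a'})$. The supremum is finite, so for small $\kappa$ we conclude that $\Theta\sup_aQ_a\lesssim2^{-n(j+k)}$. Bernstein's inequality for $\phi$ on each hyperplane now gives
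\[
\|\phi\phi'\|_{L^2(I\times\R^n)}^2\lesssim2^{(n-1)j}Q_0\lesssim2^{-j-nk}\Theta^{-1}=2^{-\beta j-2\mu k},
\]
uniformly in $I$, as required.

Next, $\lambda(i)\leq2^{\sigma i}$ whenever $\frac\beta2\leq\sigma\leq\frac{n+\alpha}2$. For such $\sigma$, a bound of size $2^{-\sigma l}$ for all $l$-waves implies a bound of size $2^{-\sigma k}$ for $k$-atoms. Hence the product estimate holds for a $j$-atom $\phi$ and a $k$-atom $\phi'$. In other words, it bounds $\|\phi'\|_{B_j}$. It therefore holds with any $f\in S_j$ in place of $\phi$, and this bounds $\|f\|_{B_k}$. The first estimate in \eqref{eq:bilinear} follows, and the second is a consequence of it.

Taking $\sigma=\frac n2$ shows that $k$-atoms have $L^\infty_tL^2_x$ norm at most $2^{-nk/2}$. This gives the bound for $\|V\|_\cP$ by $\|V\|_{L^1_tL^\infty_x}$. It also gives the first estimate in \eqref{eq:embed}, on testing with functions of $t$ alone. Finally, \eqref{eq:smoothing} and scaling give $Z(\phi)\lesssim2^{-(n+\alpha-1)l/2}$ for $l$-waves, whence $\|V\|_\cP\lesssim\|V\|_Y$.
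\end{proof}

We record two facts about $L$. First,
\begin{equation}\label{eq:comm}
[L,f_i]g_j\preceq2^{\beta i+(\alpha-\beta)\max\{i,j\}}|f_i||g_j|.
\end{equation}
For $i\leq j-5$ the symbol $|\xi+\xi'|^\alpha-|\xi'|^\alpha$ is smooth at the dyadic scales and of size $2^{i+(\alpha-1)j}$. For $i>j-5$ one uses that $LP_{\leq i+10}$ has a kernel of mass $O(2^{\alpha i})$. Second, for $(l,l')\in\cH_k$,
\begin{equation}\label{eq:hh}
\begin{gathered}
P_k\cT(f_l,g_{l'})=\int\tau_yf_l\times\tau_zg_{l'}\,d\pi(y,z),\\
\int\langle2^ky\rangle\langle2^kz\rangle\,d|\pi|\lesssim2^{k+(\alpha-1)l}\lesssim2^{\beta k+(\alpha-\beta)l}.
\end{gathered}
\end{equation}
This is because the symbol of $\cT$ factors as
\[
|\xi'|^\alpha-|\xi|^\alpha=(\xi+\xi')\cdot(\xi'-\xi)\frac{|\xi'|^\alpha-|\xi|^\alpha}{|\xi'|^2-|\xi|^2},
\]
and the quotient is smooth for $\xi,\xi'\neq0$.

\section{Multilinear estimates}

Let $u$ be a smooth solution on a compact interval $I\ni0$, and let $v\in L^\infty(I;H^s)$ solve \eqref{eq:lin}. Put $a_k=\|u_k\|_{S_k}$, $b_k=\|v_k\|_{S_k}$, and
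\[
a_k^*=\sup_{l\geq k-10}a_l,\qquad b_k^+=\sum_{l\geq k-10}2^{-\gamma(l-k)}b_l,\qquad b_k^-=\sum_{j\leq k}2^{\frac{k-j}2}b_j.
\]
These quantities are finite. Indeed, \eqref{eq:trivial} shows that $2^{\sigma k}a_k$ is in $\ell^2$ for every $\sigma\geq0$. Also $\partial_tv\in L^\infty H^{-s}$. Continuing $v_k$ by free waves and estimating $[v_k]_k$ directly, with Bernstein's inequality for the $L^4$ norm over $I$, we get
\begin{equation}\label{eq:finite}
\sup_k2^{-\frac n2k}b_k<\infty.
\end{equation}

\begin{prop}\label{prop:multi}
Let $|a|_m\leq\epsilon$, where $m\in\Z\cup\{-\infty\}$ and $\epsilon$ is small in terms of $n,s$. If $m=-\infty$, put $K=0$. If $m$ is finite, assume that $2^{\alpha m}|I|\leq\epsilon$, and that $U(m)$ has a frame with connection matrices satisfying
\[
\|\Omega_t\|_{L^1_tL^\infty_x}\leq\epsilon,\qquad\|\Omega\|_Y\leq K.
\]
Then for every $k\geq m+20$ with $\|\nabla_x\Omega\|_Y\leq2^k\epsilon$ we have
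\begin{equation}\label{eq:key}
b_k\leq C(K)\big(2^{\frac n2k}\|v_k(0)\|_{L^2}+\epsilon b_k^++a_k^*b_k^-\big).
\end{equation}
\end{prop}

\begin{proof}
The statement is scale invariant, so we take $k=0$ and drop the index from $a^*$ and $b^\pm$. By \eqref{eq:length} and \eqref{eq:embed}, $|u_{\leq h}|\geq\frac12$ for $h\geq m$, so the construction of Section 2 applies. The hypothesis gives
\begin{equation}\label{eq:hyp}
a^*\leq\epsilon,\qquad\sum_{j\geq m}\bar a_j^2\lesssim\epsilon^2.
\end{equation}
Write $\cE=\epsilon b^++a^*b^-$, and note that $a^*(b^++b^-)\leq\cE$. We shall use \eqref{eq:rules}, \eqref{eq:convex} and Lemma~\ref{lem:bilinear} freely. For instance, they give
\begin{equation}\label{eq:lowB}
\|\nabla_xq\|_B+\|Lq\|_B+\|\nabla_xq\|_{L^\infty}\lesssim\epsilon,\qquad\|w\|_B+\|Lw\|_B+\|w\|_{L^\infty}\lesssim b^-.
\end{equation}
We claim the following bounds for the normal components, where $y\in\R^n$ and $l\geq-4$:
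\begin{gather}
\|q\cdot\tau_yu_l\|_{L^2_{t,x}}\lesssim\langle y\rangle2^{-\mu l}a^*,\qquad\|q\cdot\tau_yv_l\|_{L^2_{t,x}}\lesssim\langle y\rangle2^{(\gamma-\mu)l}\cE,\label{eq:n1}\\
\|q\cdot v_0\|_{S_0}\lesssim\cE,\label{eq:n2}\\
\big\|1-|q|^2\big\|_\cP+\|q\cdot\tau_y\nabla_xq\|_\cP+\|q\cdot\tau_yLq\|_\cP\lesssim\langle y\rangle\epsilon,\label{eq:n3}\\
\|q\cdot\tau_yw\|_\cP+\|q\cdot\tau_yLw\|_\cP\lesssim\langle y\rangle(b^++b^-).\label{eq:n4}
\end{gather}
For the frame we claim
\begin{equation}\label{eq:n5}
\|\nabla_xe\|_{L^\infty}\lesssim\epsilon,\qquad\|(\partial_\nu e-\Omega_\nu e)\cdot\tau_yv_0\|_N\lesssim\langle y\rangle\cE.
\end{equation}

\medskip
\emph{Proof of \eqref{eq:n1}.} For $f\in\{u,v\}$ write
\[
q\cdot\tau_yf_l=(q-\tau_yu_{\leq l-5})\cdot\tau_yf_l+\tau_y(u_{\leq l-5}\cdot f_l),
\]
and apply \eqref{eq:orthu} or \eqref{eq:orthv} to the last term. The first term and the commutator are
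\[
\preceq\langle y\rangle\sum_{i\in\Z}\sum_{|j-l|\leq2}\min\{1,2^i\}|u_i||f_j|.
\]
Since $\min\{1,2^i\}2^{-\beta i/2}\leq2^{-\beta|i|/2}$, their $L^2$ norm is
\[
\lesssim\langle y\rangle\,\bar a_0\,2^{-\mu l}\sum_{|j-l|\leq2}\|f_j\|_{S_j}.
\]
The high-high sum has norm $\lesssim\epsilon\sum_{j\geq l-4}2^{-(n+\alpha)j/2}\|f_j\|_{S_j}$. Both bounds suffice, since $\frac{n+\alpha}2>\mu$ and $\frac{n+\alpha}2\geq\gamma$. The additional term in \eqref{eq:orthv} contributes
\[
2^{-\mu l}a^*\sum_{j\leq l}2^{-\frac\beta2j}b_j\lesssim2^{(\gamma-\mu)l}a^*(b^++b^-).
\]

\medskip
\emph{Proof of \eqref{eq:n2}.} Use \eqref{eq:orthv} with $k=0$. By the $L^\infty$ bounds in \eqref{eq:lowB}, the commutator contributes $\epsilon b^+$ and the last term contributes $a^*b^-$. If $g$ is the kernel of $P_0$, then Cauchy--Schwarz gives
\[
|P_0(u_l\cdot v_{l'})|\lesssim\|u_l\|_{L^\infty_tL^2_x}\big(|g|*|v_{l'}|^2\big)^{\frac12}.
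\]
By \eqref{eq:convex}, the $S_0$ norm of this is $\lesssim2^{-nl/2}a_l\,2^{-\beta l'/2}b_{l'}$. The sum over $\cH_0$ is $\lesssim\epsilon b^+$.

\medskip
\emph{Proof of \eqref{eq:n3} and \eqref{eq:n4}.} By \eqref{eq:lowB} we have $\|q-\tau_yq\|_B\lesssim|y|\epsilon$, and it suffices to treat $y=0$. From \eqref{eq:orthlow} and $2\mu>\gamma$ we obtain
\[
\big\|1-|q|^2\big\|_\cP\lesssim\epsilon^2,\qquad\|q\cdot w\|_\cP\lesssim\epsilon(b^++b^-).
\]
These two functions have bounded Fourier support, so $\nabla_x$ and $L$ act on them through integrable kernels. This settles $q\cdot\nabla_xq=\frac12\nabla_x|q|^2$.

Next, $q\cdot Lw=L(q\cdot w)-[L,q\cdot]w$, and \eqref{eq:comm} gives
\[
\|[L,q\cdot]w\|_\cP\lesssim\sum_{i,j\leq0}2^{\frac\beta2i}a_i\,2^{-\frac\beta2j}b_j\lesssim\epsilon b^-.
\]
For the remaining term, symmetry and \eqref{eq:comm} yield
\[
2q\cdot Lq-L|q|^2\preceq\sum_{i\leq j\leq-5}2^{\beta i+(\alpha-\beta)j}|u_i||u_j|.
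\]
Since $|u_i|\lesssim1$, the part with $j<m$ has $L^1_tL^\infty_x$ norm $\lesssim2^{\alpha m}|I|\leq\epsilon$. The part with $j\geq m$ has $\cP$ norm
\[
\lesssim\sum_{j\geq m}\sum_{i\leq j}2^{\frac\beta2(i-j)}a_ia_j\leq\sum_{j\geq m}\bar a_j^2\lesssim\epsilon^2.
\]

\medskip
\emph{Proof of \eqref{eq:n5}.} From $\partial_tu=\frac12\cT(u,u)$, \eqref{eq:tri} and \eqref{eq:hh},
\[
\partial_tu_i\preceq2^{\alpha i}|\tilde u_i|+\sum_{\cH_i}2^{\beta i+(\alpha-\beta)l}|u_l||u_{l'}|.
\]
Let $j-1\leq h\leq j$ with $m<j\leq-5$. We sum over $i\leq j+1$, and use $|u_{l'}|\lesssim1$ in the terms with $l\leq j$. For all $\nu$, the spatial derivatives being simpler, this gives
\[
\partial_\nu u_{\leq h}\preceq\sum_{i\leq j+3}2^{\beta i}|u_i|+\sum_{l>j,\ |l-l'|\leq10}2^{\beta j+(\alpha-\beta)l}|u_l||u_{l'}|.
\]
Now $2^{(\alpha-\beta)l}\min\{2^{-\beta l},2^{-2\mu l}\}\leq2^{-\beta l}$ for every $l$. Hence
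\begin{equation}\label{eq:GR}
|\partial_\nu u_{\leq h}|\leq G_h+R_h,\qquad\|G_h\|_B\lesssim2^{\frac\beta2j}\bar a_j,\qquad\|R_h\|_\cP\lesssim\bar a_j^2.
\end{equation}
The function $\partial_hu_{\leq h}$ lives at frequency $\sim2^j$. It is bounded, and its $B$ norm is $\lesssim2^{-\beta j/2}\bar a_j$. Thus \eqref{eq:frame} and \eqref{eq:hyp} imply
\[
\|A_\nu\|_\cP\lesssim\sum_{j\geq m}\bar a_j^2\lesssim\epsilon^2.
\]
By \eqref{eq:frame}, and \eqref{eq:GR} with $h=-5$, the $N$ norm in \eqref{eq:n5} is
\[
\lesssim\|G_{-5}\|_B\|q\cdot\tau_yv_0\|_{L^2_{t,x}}+\big(\|R_{-5}\|_\cP+\|A_\nu\|_\cP\big)b_0\lesssim\langle y\rangle\cE.
\]
The first bound in \eqref{eq:n5} follows from \eqref{eq:frame}, since $|\nabla_xu_{\leq h}|\lesssim2^h\epsilon$ for $h\geq m$ and $\|\Omega\|_{L^\infty}\leq\epsilon$.

\medskip
We can now show that the right side of \eqref{eq:psi} has $N$ norm $\lesssim(1+K)\cE$. By \eqref{eq:cross},
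\[
|e\cdot(X\times X')|\lesssim|q\cdot X||X'|+|X||q\cdot X'|.
\]

\emph{(1): low high interactions.} The term $F_1$ is an integral, against rapidly decaying measures, of products $\tau_yg\times\tau_zv_l$ with $g\in\{\partial_jq,Lq\}$ and $|l|\leq2$. We have
\begin{align*}
\|e\cdot(\tau_yg\times\tau_zv_l)\|_N&\lesssim\|q\cdot\tau_yg\|_\cP\|v_l\|_{S_0}+\|g\|_B\|q\cdot\tau_zv_l\|_{L^2_{t,x}}\\
&\lesssim\langle y\rangle\langle z\rangle\cE.
\end{align*}

\emph{(2): high low interactions.} The term $F_2$ has the same form, with $g\in\{w,Lw\}$ and with $u_l$ in place of $v_l$. The same inequality gives the bound $\langle y\rangle\langle z\rangle a^*(b^++b^-)$.

\emph{(3): high high interactions.} We use \eqref{eq:hh}, placing the normal component into $L^2_{t,x}$ and the other factor into $B$. As $\alpha-\beta-2\mu=-n$ and $\gamma<n$,
\[
\|e\cdot F_3\|_N\lesssim\sum_{\cH_0}2^{-nl}\big(a^*b_{l'}+a_l2^{\gamma l}\cE\big)\lesssim\cE.
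\]

\emph{(4): the frame terms.} The term $F_4$ is controlled by \eqref{eq:n3}, \eqref{eq:n5} and $\|\Omega_t\|_\cP\lesssim\epsilon$. In $F_5$, \eqref{eq:n5} allows us to replace $\partial_je$ by $\Omega_je$. The bracket is then $\lesssim V|\tau_yv_0|$, where
\[
V=|\tau_{\theta y}\Omega-\Omega|+\epsilon|y||\Omega|,\qquad\|V\|_Y\lesssim(1+K)\epsilon|y|.
\]
So $\|F_5\|_N\lesssim(1+K)\epsilon b_0$. Lastly $F_6\preceq|\nabla_x\Omega||v_0|$, whence $\|F_6\|_N\lesssim\epsilon b_0$.

\medskip
Lemma~\ref{lem:linear} now gives $\|\psi\|_{S_0}\leq C(K)(\|v_0(0)\|_{L^2}+\cE)$. By \eqref{eq:cross},
\[
|v_0|\lesssim|\psi|+\big|[\tilde P_0,e\cdot]v_0\big|+|q\cdot v_0|.
\]
The last two terms have $S_0$ norm $\lesssim\cE$ by \eqref{eq:n5} and \eqref{eq:n2}. This proves \eqref{eq:key}.
\end{proof}

\section{The bootstrap argument}

We first construct local smooth solutions. As in \cite{SSB}, where $s=1$, we discretise in space and estimate time derivatives.

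\begin{lem}\label{lem:local}
For smooth data, \eqref{eq:main} has a unique maximal smooth solution, and it conserves \eqref{eq:cons}. Let $W(t)=\|\langle\xi\rangle^\alpha\widehat{u-p}\|_{L^1_\xi}$. On a bounded interval, each Sobolev norm of $u-p$ is controlled by $\sup W$ and by Sobolev norms of the data, and the solution continues as long as $W$ is bounded. Two smooth solutions on a compact interval $I\ni0$ satisfy
\begin{equation}\label{eq:diff}
\|u-u'\|_{L^\infty(I;H^s)}\leq C\|\varphi-\varphi'\|_{H^s},
\end{equation}
where $C$ depends on $|I|$ and on a high Sobolev norm of the two solutions.
\end{lem}

\begin{proof}
Replace $\R^n$ by $\delta\Z^n$, and replace $|\xi|$ in all symbols and norms by the subadditive function $\delta^{-1}(\sum_j|e^{i\delta\xi_j}-1|^2)^{1/2}$. Then \eqref{eq:main} is an ordinary differential equation for $f=u-p\in\ell^2$. It preserves $|u|=1$. It preserves \eqref{eq:cons} too, because $\langle f,u\times Lf\rangle=\langle f,p\times Lf\rangle=0$ and $Lu\cdot\partial_tu=0$. Its solution is therefore global. All bounds below are uniform in $\delta$.

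Say that an expression has \emph{order $r$}, where $r\geq0$, if it is a finite sum of multilinear Fourier multipliers in $f$ with symbols $O(M_1^rM_2^\alpha)$. Here $M_1\geq M_2$ are the two largest of the weights $\langle\xi_a\rangle$ of the inputs, and $M_2=1$ for linear terms. By Young's inequality, its $H^\sigma$ norm is at most $C(W)\|f\|_{H^{\sigma+r}}$ for $\sigma\geq0$. Multiplication by $u$ preserves the order, and $\partial_t$ raises it by $\alpha$.

Let $d\geq1$, $z=\partial_t^du$ and $\sigma_d=d\alpha+s$. The symbols of $\partial_t^if$ are $O(M_1^{i\alpha})$. By the Leibniz rule, $\partial_tz=u\times Lz+R$ with $R$ of order $d\alpha$. We have $Lz\cdot(u\times Lz)=0$ and $\langle z,u\times Lz\rangle=\langle Lz,z\times u\rangle$. Hence
\[
E_d=\|f\|_{L^2}^2+\|z\|_{L^2}^2+\langle Lz,z\rangle
\]
satisfies $E_d+|E_d'|\leq C(W)\|f\|_{H^{\sigma_d}}^2$.

To see that $E_d$ is coercive, let $J=u\times$. We use the inequality
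\[
\big||\xi+\xi'|^r-|\xi'|^r\big|\lesssim|\xi|^\beta|\xi'|^{r-\beta}\qquad(|\xi|\leq|\xi'|).
\]
It shows that $[L^i,J]Lu$ has order $(i+1)\alpha-\beta$ for $i\geq1$. So does $(\partial_tJ^i)L^iu$. By induction, $z-J^dL^du$ has order $d\alpha-\beta$. The same inequality shows that $2u\cdot L^du=2u\cdot L^du-L^d(u\cdot u)$ has order $d\alpha-\beta$. Since $-J^2$ is the tangential projection, $L^du-(-J)^dz$ has this order as well. Thus
\[
\|f\|_{H^{\sigma_d}}\leq C(W)\big(\|z\|_{H^s}+\|f\|_{H^{\sigma_d-\beta}}\big).
\]
Interpolation gives $\|f\|_{H^{\sigma_d}}^2\leq C(W)E_d$, and therefore $|E_d'|\leq C(W)E_d$.

If $\sigma_d>\frac n2+2\alpha$, then $|W'|\leq C(W)E_d^{1/2}$. So $W$, and with it every $E_d$, stays bounded for a time independent of $\delta$. As $\delta\to0$, a subsequence of the band-limited interpolants converges, weakly in each $H^\sigma$ and locally uniformly, to a smooth solution. The same computations on $\R^n$ give the conservation laws and the continuation criterion. Finally, $z=u-u'$ solves $\partial_tz=u\times Lz+z\times Lu'$. Differentiating $\|z\|_{L^2}^2+\langle Lz,z\rangle$ proves \eqref{eq:diff}, and hence uniqueness.
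\end{proof}

We consider two kinds of classes of smooth data. With $M\geq1$ and an integer $m\geq0$, they are defined by
\begin{itemize}
\item[(S)] $\|\varphi\|_{\dot H^{n/2}}\leq\epsilon_1$;
\item[(L)] $\|\varphi-p\|_{H^{\max\{s,n/2\}}}\leq M$, \ $|\varphi_{\leq h}|\geq\frac34$ for $h\geq0$, \ and $|c(\varphi)|_m\leq\epsilon_1$.
\end{itemize}

\begin{prop}\label{prop:boot}
Let $\epsilon_1$ be small in terms of $n,s$ and, in case {\rm(L)}, of $M$. For each class there are $T>0$, $C>0$ and $r\in\ell^2$, with $T=\infty$ and $r=0$ in case {\rm(S)}, such that the following holds. For $\varphi$ in the class the smooth solution exists for $|t|<T$. On every compact interval $I\subset(-T,T)$ containing $0$ we have, with $c=c(\varphi)$,
\begin{equation}\label{eq:envelope}
a_k\leq C\sum_l2^{-\frac\beta4|k-l|}(c_l+r_l),\qquad\|2^{\sigma k}a_k\|_{\ell^2}\leq C\|2^{\sigma k}(c_k+r_k)\|_{\ell^2}.
\end{equation}
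Here $\sigma=\alpha+1$, and any other fixed $\sigma>0$ can be included by changing the constants. In case {\rm(S)}, and in case {\rm(L)} when $s<1$, solutions $v\in L^\infty(I;H^s)$ of \eqref{eq:lin} obey
\begin{equation}\label{eq:linbound}
\|v\|_{L^\infty_tL^2_x}\leq C\|v(0)\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
In case (S) put $m=k_*=-\infty$ and $K=0$, and skip the first step. In case (L) the constants are chosen in the order $K$, $\epsilon$, $\epsilon_1$, $k_*$, $T$, and the first three do not depend on $m$. We work on an interval $I\subset(-T,T)$ on which $u$ exists.

\medskip
\emph{(1): the low frequencies in case {\rm(L)}.} By \eqref{eq:cons}, $\|u-p\|_{H^s}\lesssim M$. Using $\langle\partial_tu,g\rangle=\langle Lu,g\times u\rangle$ for band-limited $g$, we obtain
\begin{equation}\label{eq:slow}
\|\partial_tu_{\leq k}\|_{L^1_tL^2_x}\leq C(M,k)T.
\end{equation}
In particular $|u_{\leq h}|\geq\frac12$ for $0\leq h\leq m$, if $T$ is small.

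We construct a frame $E$ over the identity map of $S^2$. Transport $e_p$ parallel along the geodesics issuing from $p$, and $\bar e_p$ along those issuing from $-p$. Multiply the resulting fields by smooth functions $\chi_1,\chi_2\geq0$ with $\chi_1^2+\chi_2^2=1$, which vanish near $-p$ and near $p$ respectively. The covariant derivative of $E$ then vanishes at $p$.

Locally we may write $E^a=z_a\hat e$ with $|\hat e|^2=2$, and the covariant derivative of $E^a$ as $z_a'\hat e$. Then $|z|=1$ and $\operatorname{Re}z^*z'=0$. The matrix valued one-form
\[
\Xi=z'z^*-z(z')^*-(z^*z')zz^*
\]
is anti-Hermitian, is independent of $\hat e$, vanishes at $p$, and satisfies $\Xi z=z'$. Pull $E$ back by $U(h)$ at $h=0$, and transport it to $h=m$. By \eqref{eq:frame}, the resulting frame has connection matrices
\[
\Omega_\nu=\Xi_U(\partial_\nu U)\big|_{h=0}+i\int_0^mU\cdot(\partial_hU\times\partial_\nu U)\,dh.
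\]
The first term is $O(|u_{\leq0}-p||\partial_\nu u_{\leq0}|)$.

Let $\|g\|_*=\|g(0)\|_{L^2}+\|\partial_tg\|_{L^1_tL^2_x}$. If $g$ and $g'$ have frequencies $\lesssim2^i$ and $\lesssim2^j$, then Cauchy--Schwarz and Bernstein's inequality on hyperplanes give
\[
\|gg'\|_Y\lesssim2^{\frac{n-1}2(i+j)}\|g\|_*\|g'\|_*.
\]
For small $T$, \eqref{eq:slow} shows that $\|u_{\leq0}-p\|_*\lesssim M$, and that the numbers $c_j'=2^{nj/2}\|u_j\|_*$, $j\leq m+5$, have $\ell^2$ norm $\lesssim M$. Hence
\[
\|\Omega\|_Y\lesssim M^2+\sum_{i\leq j+3\leq m+5}2^{\frac{i-j}2}c_i'c_j'\lesssim M^2.
\]
This fixes $K=K(M)$, independently of $m$.

Each term of $\nabla_x\Omega$ contains two factors among the $u_{\leq h}-p$, $0\leq h\leq m$, and their derivatives. So $\|\nabla_x\Omega\|_Y\leq C(M,m)$, and we choose $k_*\geq m+20$ with $2^{k_*}\epsilon\geq C(M,m)$. By \eqref{eq:slow} and \eqref{eq:trivial}, we can then decrease $T$ so that $2^{\alpha m}|I|\leq\epsilon$, $\|\Omega_t\|_{L^1_tL^\infty_x}\leq\epsilon$, and
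\[
a_k\lesssim c_k+r_k\quad\text{for }k<k_*,\qquad\text{where }r_k=\epsilon_12^{k-k_*}1_{k<k_*}.
\]

\medskip
\emph{(2): the bounds for $u$.} Assume for the moment that $|a|_m\leq\epsilon$. Apply Proposition~\ref{prop:multi} to $v=\partial_ju$ and sum over $j$. We have $\sum_j\|\partial_ju_k\|_{S_k}\sim2^ka_k$ and $\gamma-1\geq\frac\beta2$. Therefore
\[
2^{-k}b_k^+\lesssim\min\{\bar a_k,a_k^*\},\qquad2^{-k}b_k^-\lesssim\bar a_k.
\]
Both $\bar a_k$ and $a_k^*$ are $O(\epsilon)$ for $k\geq k_*$. Together with the first step, this gives for all $k$
\[
a_k\leq C(K)\big(c_k+r_k+\epsilon\min\{\bar a_k,a_k^*\}\big).
\]
Convolve with $2^{-\beta|\cdot|/4}$. If $\epsilon$ is small in terms of $K$, the term with $\bar a_k$ is absorbed, and we get the first bound in \eqref{eq:envelope}. The second follows in the same way from $\|2^{\sigma k}a_k^*\|_{\ell^2}\lesssim_\sigma\|2^{\sigma k}a_k\|_{\ell^2}$. In particular,
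\[
|a|_m\leq C'(K)\epsilon_1.
\]

To remove the assumption, fix a compact interval of existence in $(-T,T)$. Enlarge $I$ within it by a length at most $\delta$ at each end. By \eqref{eq:embed} and \eqref{eq:trivial}, the new sequence satisfies $|a|_m\lesssim C'(K)\epsilon_1+C(u)\delta$. This is less than $\epsilon$ if $\epsilon_1$ and $\delta$ are small. Starting from $I=\{0\}$, we cover the interval in finitely many steps. Now \eqref{eq:envelope} and \eqref{eq:cons} bound $u-p$ in $H^{\frac n2+\alpha+1}$, and hence they bound $W$. By Lemma~\ref{lem:local}, $u$ exists for $|t|<T$.

\medskip
\emph{(3): the bound for $v$.} Put $d_k=2^{-nk/2}b_k$, a bounded sequence by \eqref{eq:finite}. Since $\gamma-\frac n2=\frac\beta2\leq\frac{n-1}2$, \eqref{eq:key} gives
\[
d_k\leq C(K)\big(\|v_k(0)\|_{L^2}+\epsilon\bar d_k\big)\qquad(k\geq k_*).
\]
In case (S), absorption as above yields $\|d\|_{\ell^2}\lesssim\|v(0)\|_{L^2}$, and \eqref{eq:linbound} follows from \eqref{eq:embed}.

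In case (L), we use \eqref{eq:trivial} for $k<k_*$ and obtain
\[
\|v\|_{L^\infty_tL^2_x}\leq C(K)\big(\|v(0)\|_{L^2}+\|(\partial_t-iL)v_{\leq k_*}\|_{L^1_tL^2_x}\big).
\]
If $s<1$ and $|\xi+\xi'|\leq2^{k_*+1}$, the symbol $|\xi'|^\alpha-|\xi|^\alpha$ of $\cT$ is $O_{k_*}(\langle\xi\rangle)$. By Cauchy--Schwarz in frequency, the last norm is at most
\[
C(k_*)T\big(1+\|u-p\|_{L^\infty_tH^1_x}\big)\|v\|_{L^\infty_tL^2_x}.
\]
The $H^1$ norm is controlled by \eqref{eq:envelope} and \eqref{eq:cons}, since $n\geq2$. So this term is absorbed after a last reduction of $T$.
\end{proof}

\section{Proof of Theorems~\ref{thm:small} and~\ref{thm:large}}

\emph{Smooth solutions.} Take $\epsilon_0\ll\epsilon_1$. Global existence and part (i) of Theorem~\ref{thm:small} follow from case (S) of Proposition~\ref{prop:boot} and from \eqref{eq:embed}.

Suppose that the infimum in Theorem~\ref{thm:large}(i) vanishes. By \eqref{eq:cons}, $u(t)-p$ is then bounded in $H^{\max\{s,n/2\}}$ for $0\leq t<T^*$, and $\sup_t|c(u(t))|_m\to0$ as $m\to\infty$. After one rescaling, \eqref{eq:length} gives $|u_{\leq h}(t)|\geq\frac34$ for all $h\geq0$ and $0\leq t<T^*$. Choosing first $M$ and then $m$, we place all the $u(t)$ in a single class (L). They have a common time of existence, which contradicts $T^*<\infty$. This proves part (i). If $s>\frac n2$, then \eqref{eq:cons} gives
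\[
\|P_{>k}u(t)\|_{\dot H^{n/2}}\lesssim2^{(\frac n2-s)k}\|\varphi\|_{\dot H^s},
\]
and part (ii) follows. Negative times are treated in the same way.

\medskip
\emph{Approximation of the data.} Let $\Pi(g)=g/|g|$ on a large annulus containing $S^2$, extended to a smooth compactly supported map on $\R^3$. For uniformly bounded $g\in p+H^{n/2}$, write $\Pi(g)=\Pi(g_{\leq k})+O(|g_{>k}|)$. The chain rule and the Gagliardo--Nirenberg inequality give $\|\nabla^n\Pi(g_{\leq k})\|_{L^2}\lesssim\|\nabla^ng_{\leq k}\|_{L^2}$. Consequently
\begin{equation}\label{eq:moser}
c_k(\Pi(g))\lesssim\sum_j2^{-|j-k|}c_j(g).
\end{equation}
Since $\Pi$ is Lipschitz on $L^2$, it follows that $\Pi$ is continuous in $H^{n/2}$ on uniformly bounded maps. By \eqref{eq:length}, every $\varphi\in H_p^{n/2}$ is thus the limit of the smooth data $\Pi(\varphi_{\leq h})$ as $h\to\infty$.

In the setting of Theorem~\ref{thm:large}(iii), rescale so that $|c(\varphi_*)|_0$ is small. Then choose $M$ and $m$ so that all smooth data in some neighbourhood of $\varphi_*$ lie in the class (L).

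\medskip
\emph{Dependence on the data.} Let $\varphi^\theta$, $0\leq\theta\leq1$, be a smooth path of smooth data in a class for which \eqref{eq:linbound} holds. On a compact interval $I$ the solutions $u^\theta$ are bounded in every $H^\sigma_p$. By \eqref{eq:diff} they are Lipschitz in $\theta$ with values in $L^\infty(I;H^s)$.

Fix $t\in I$. The $L^2$ valued map $\theta\mapsto u^\theta(t)-p$ is differentiable almost everywhere. At such a $\theta$, a subsequence of the difference quotients converges weakly in $H^s$, uniformly on $I$, to a solution $v$ of \eqref{eq:lin}. It has $v(0)=\partial_\theta\varphi^\theta$ and $v(t)=\partial_\theta u^\theta(t)$. Hence
\begin{equation}\label{eq:path}
\sup_t\|u^1(t)-u^0(t)\|_{L^2}\leq C\int_0^1\|\partial_\theta\varphi^\theta\|_{L^2}\,d\theta.
\end{equation}

Let $\varphi\neq\varphi'$ be smooth data, both satisfying \eqref{eq:smalldata} or both very close to $\varphi_*$. Choose $h_0$ so that $2^{nh_0/2}\|\varphi-\varphi'\|_{L^2}$ equals a small fixed constant. Then $|\varphi_{\leq h_0}-\varphi'_{\leq h_0}|\leq\frac14$. For $h_1>h_0$, follow $\varphi_{\leq h}$ from $h_1$ down to $h_0$, then the segment to $\varphi'_{\leq h_0}$, and then $\varphi'_{\leq h}$ up to $h_1$. Apply $\Pi$ to this path.

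In the small case, \eqref{eq:length} and \eqref{eq:moser} show that the result lies in (S). In the large case, as $\varphi,\varphi'\to\varphi_*$ we have $h_0\to\infty$, and the whole path converges to $\varphi_*$ in $H^{n/2}$. So the result lies in (L). Its length in $L^2$ is
\[
\lesssim\|\varphi-\varphi'\|_{L^2}+2^{-\frac n2h_0}\big(\|\varphi\|_{\dot H^{n/2}}+\|\varphi'\|_{\dot H^{n/2}}\big)\leq C\|\varphi-\varphi'\|_{L^2}.
\]
We apply \eqref{eq:path} and let $h_1\to\infty$, using \eqref{eq:diff}. This proves the Lipschitz bounds in both theorems.

If smooth data converge in $H^{n/2}$, the solutions therefore converge in $L^\infty_tL^2_x$. By the first bound in \eqref{eq:envelope}, their high frequency tails in $L^\infty_t\dot H^{n/2}_x$ are uniformly small. So they converge in $L^\infty_tH^{n/2}_x$. As smooth data are dense, this proves Theorem~\ref{thm:small}(ii) and Theorem~\ref{thm:large}(iii).

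\medskip
\emph{Scattering.} Let $\varphi$ be smooth and satisfy \eqref{eq:smalldata}. Then $u-p$ is bounded in $H^{\frac n2+\alpha+1}$ on $\R$. Each $u_k$ is thus Lipschitz on $\R^{1+n}$, and it belongs to $L^4(\R^{1+n})$ by \eqref{eq:bilinear}. So $\|u_k(t)\|_{L^\infty}\to0$, and by dominated convergence
\begin{equation}\label{eq:decay}
\sum_k\|u_k(t)\|_{L^\infty}\longrightarrow0\qquad(|t|\to\infty).
\end{equation}
In particular $p\cdot(u-p)=-\frac12|u-p|^2$ tends to zero in $L^2$, and by interpolation in $H^{n/2}$.

Take $v=\partial_ju$ and $m=-\infty$ in \eqref{eq:psi}. The right side is bounded in $N$ uniformly in $I$. By \eqref{eq:variation}, $e^{-itL}\psi(t)$ has finite quadratic variation on $\R$, and so it converges in $L^2$ as $t\to\pm\infty$. The transport equation for $e$ and \eqref{eq:decay} show that $e\to(e_p,0)$ uniformly in $x$. It follows that $e^{-itL}P_k(e_p\cdot u)$ converges in $L^2$ for $k=0$, and by scaling for every $k$.

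The uniform bound in $H^{\frac n2+\alpha+1}$ lets us sum over $k$. Thus $e^{-itL}(e_p\cdot u)$ converges in $\dot H^{n/2}$, with limits in $H^{n/2}$. The isometry $X\mapsto e_p\cdot X$ from $T_pS^2$ onto $\C$ turns $p\times$ into multiplication by $i$, so this is Theorem~\ref{thm:small}(iii) for smooth data. The assertion is stable under limits in $C_b(\R;H_p^{n/2})$, and part (ii) extends it to rough data. The proof of both theorems is complete. \qed

\end{document}
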